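\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\WC}{WC}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
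\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Rational multisections and supersingular elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which supersingular elliptic surfaces generically have a rational multisection.
Fix a supersingular jacobian elliptic surface over $\PP^1$ with ordinary generic fibre,
and a list of multiplicities prime to the characteristic.
The generic surface with these data has a rational multisection exactly if it is rational, Enriques or K3,
or if it belongs to one explicit series of \'etale quotients.
In all other cases it contains only finitely many rational curves.
It follows that Artin's unirationality conjecture does not extend to homotopy K3 surfaces in any positive characteristic,
and that a unirational surface can have a Tate--Shafarevich twist with finitely many rational curves.
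\end{abstract}

\maketitle

\section{Introduction}

An elliptic fibration without section becomes accessible once it has a rational multisection,
since it then acquires a section after a base change $\PP^1\to\PP^1$.
Hulek and Sch\"utt use this to describe the Enriques surfaces with a rational bisection that splits on the K3 cover \cite{HS}.
In positive characteristic, rational multisections are also tied to the problem of unirationality.
A unirational surface is supersingular, that is, $\rho=b_2$ \cite{Sh1}.
The converse was conjectured by Artin for K3 surfaces \cite{Artin}
and by Shioda for all simply connected surfaces \cite{Sh2}.

Artin's conjecture holds in characteristic two \cite{RS}.
Zou has recently proved it for Artin invariant at most nine \cite{Zou}.
His argument rests on two facts:
the twists of a supersingular jacobian K3 surface move in a continuous family,
and the generic twist has a rational multisection.
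The first fact holds for every supersingular jacobian elliptic surface over $\PP^1$ with $p_g>0$.
This raises the question how far the second one extends.

The purpose of this paper is to answer that question.
We fix a supersingular jacobian elliptic surface $J$ with ordinary generic fibre,
and consider the generic elliptic surface $Z$ with jacobian $J$ and with prescribed multiplicities prime to the characteristic.
Our main result (Theorem \ref{Thm:main}) states that
\emph{$Z$ has a rational multisection if and only if it is a rational, Enriques or K3 surface,
or a free quotient built from torsion sections of a rational elliptic surface}.
The last case generalises an example from \cite{HS}.
In every other case all rational curves on $Z$ are fibre components, so there are only finitely many.

Thus Shioda's conjecture fails in \emph{every} simply connected family of Kodaira dimension one of this kind.
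Two instances deserve mention, both valid in all positive characteristics.
There are simply connected surfaces with $p_g=1$ and $\rho=b_2=22$ that contain only finitely many rational curves;
so the analogue of Artin's conjecture for Kodaira's homotopy K3 surfaces is false (Theorem \ref{Thm:hK3}).
There are also simply connected elliptic surfaces without any multiple fibre
that contain only finitely many rational curves,
although \'etale locally over the base they are isomorphic to a unirational surface (Theorem \ref{Thm:twist}).

Shioda's conjecture was first disproved by Church \cite{Church}.
His examples are product-quotient surfaces of general type, in a certain infinite set of characteristics,
and his obstruction comes from symmetric differentials.
The closest earlier result on twists is due to Bragg and Lieblich,
who exclude purely inseparable multisections on very general supersingular K3 surfaces \cite{BL}.
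Over the complex numbers, Ulmer determined the rational curves on a very general jacobian elliptic surface with $p_g\geq 2$ \cite{Ulmer}.
In our setting the jacobian is fixed, and all of $H^2$ is algebraic.

Our method is a degeneration argument, in the tradition of Matsusaka's theorem on the specialisation of ruled varieties \cite{Matsusaka}.
We let the twist go to infinity and look at a small disc in the base curve.
For the right radius, the surface reduces to an \'etale quotient of $E_0\times B$,
where $E_0$ is an elliptic curve and $B$ is an abelian cover of the line.
A rational multisection forces $B$ to be rational.
Apart from the cases listed above, we can arrange that it is not.

The method has two limitations.
It needs a transcendental parameter, so unlike \cite{Church} it gives no examples over $\bar\F_p$.
It also does not decide Artin's conjecture for Artin invariant ten, which remains open in odd characteristic.

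Section \ref{s:prel} collects the background on elliptic surfaces and their Brauer groups.
The classification is stated in Section \ref{s:gen}.
Section \ref{s:disc} introduces the degeneration and applies it to surfaces with rational jacobian.
Section \ref{s:wild} treats twists of $p$-power order and completes the proof.
The applications to unirationality follow in Section \ref{s:appl}.

\section{Elliptic surfaces and their twists}
\label{s:prel}

This section reviews known material; a general reference is \cite[Ch.~4]{CDL}.
We work over an algebraically closed field $k$ of characteristic $p>0$.
A smooth projective surface is called \emph{supersingular} if $\rho=b_2$.

\subsection{Elliptic fibrations}
\label{ss:ell}

By an elliptic surface we mean a smooth projective surface with a relatively minimal fibration over $\PP^1$
whose generic fibre is a smooth curve of genus one.
The coordinate on $\PP^1$ is denoted by $s$.
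Throughout, $J$ is a jacobian elliptic surface with at least one singular fibre, and $E/k(s)$ is its generic fibre.
Then $\chi=\chi(\OO_J)\geq 1$, $H^1(J,\OO_J)=0$ and $p_g=p_g(J)=\chi-1$.
The group $\Pic(J)=\NS(J)$ is torsion-free.

For an algebraically closed field $\Omega\supset k$ we write
\[
\WC(\Omega)=H^1(\Omega(s),E).
\]
A class $\xi\in\WC(\Omega)$ defines an elliptic surface $Z=Z_\xi$ over $\Omega$ with jacobian $J_\Omega$.
The surfaces $Z$ and $J$ have the same invariants $\chi$, $b_2$ and $\rho$ (see \cite[Ch.~4]{CDL}, \cite{LLR}).
In particular, $Z$ is supersingular if and only if $J$ is.

A \emph{multisection} is an irreducible curve on $Z$ that is not contained in a fibre.
Its genus always means the geometric genus.
Thus $Z_\xi$ has a multisection of genus at most $g$
if and only if $\xi$ splits over a finite extension $L/\Omega(s)$ of genus at most $g$, separable or not.
By spreading out and specialising, this property is unaffected by enlarging $\Omega$.
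If there is no rational multisection, then $Z$ contains only finitely many rational curves,
all of them components of singular fibres.

Suppose that the multiple fibres $m_1F_1,\hdots,m_rF_r$ of $Z$ have multiplicities prime to $p$.
Then they are tame, and with $F$ denoting a fibre, the canonical bundle formula \cite{BM} reads
\begin{eqnarray}
\label{eq:K}
K_Z=(\chi-2)F+\sum_{i=1}^r(m_i-1)F_i.
\end{eqnarray}
Hence $Z$ has Kodaira dimension one except in the following cases:

\begin{center}
\begin{tabular}{ccc}
\hline
$\chi$ & multiple fibres & surface\\
\hline
$1$ & $r\leq 1$ & rational\\
$1$ & $r=2,\; m_1=m_2=2$ & Enriques\\
$2$ & $r=0$ & K3\\
\hline
\end{tabular}
\end{center}

\subsection{Local invariants}
\label{ss:local}

Let $K_v$ be the completion of $k(s)$ at $v\in\PP^1(k)$.
There is an exact sequence
\begin{eqnarray}
\label{eq:OS}
0\to\Br(J)\to\WC(k)\to\bigoplus_v H^1(K_v,E),
\end{eqnarray}
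in which the first map comes from the Leray spectral sequence of the fibration \cite[\S4]{Gr}.
The order of the local invariant $\xi_v$ is the multiplicity of the fibre of $Z_\xi$ at $v$.
Since $J$ has a singular fibre, the theory of Ogg and Shafarevich shows that
every element of order prime to $p$ in the direct sum comes from $\WC(k)$ \cite{Raynaud}.

Assume that the fibre $J_v$ is smooth and that $M$ is prime to $p$.
Then $E(K_v)$ is $M$-divisible and $E[M]$ is constant over $K_v$, so that
\begin{eqnarray}
\label{eq:local}
H^1(K_v,E)[M]=H^1(K_v,E[M])=\mathrm{Hom}(\mu_M,J_v[M]).
\end{eqnarray}
Explicitly, a local invariant of order $m$ prime to $p$ is induced from the Kummer extension of $K_v$ of degree $m$
by an embedding $\mu_m\hookrightarrow E(K_v)$.

\subsection{Brauer groups}
\label{ss:Br}

Let $N=p^n$. We use flat cohomology.
By a theorem of Artin and Milne \cite{Milne},
the \'etale sheaf associated with
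\begin{eqnarray}
\label{eq:H}
T\mapsto H^2(J\times T,\mu_N)
\end{eqnarray}
on perfect $k$-schemes is represented by the perfection $H$ of a commutative algebraic group.
Its identity component $U$ is unipotent.
The corresponding sheaves in degrees $0$ and $1$ vanish, because the Picard scheme of $J$ is discrete and torsion-free.
Hence \eqref{eq:H} is already a sheaf.
The Kummer sequence gives a homomorphism
\[
\beta: H(\Omega)\to\Br(J_\Omega)\subset\WC(\Omega)
\]
with image $\Br(J_\Omega)[N]$ and with finite kernel $\NS(J)/N$.

For large $n$, the dimension of $U$ is the domino number $T^{0,2}$ of $J$ (see \cite[IV.3]{IR}, and \cite{GSY} for a recent account).
Suppose that $J$ is supersingular.
Then $\Br(J)$ has finite exponent, and all slopes of $H^2$ equal one.
Since $b_1=0$, Crew's formula \cite{Crew} reduces to $\chi=1+T^{0,2}$.
In this case we always take $N$ so large that
\begin{eqnarray}
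\label{eq:dim}
\beta(H(k))=\Br(J)[p^\infty]\;\;\;\text{ and }\;\;\;\dim U=p_g.
\end{eqnarray}
For K3 surfaces this is the one-parameter family of twists found by Artin \cite{Artin}.

\subsection{Fundamental groups}

The next statement is familiar over the complex numbers. We include a proof in our setting.

\begin{Lemma}
\label{Lem:pi1}
Let $Z$ be an elliptic surface with jacobian $J$ whose multiplicities are prime to $p$.
If $r\leq 1$, or if $r=2$ and $m_1,m_2$ are coprime, then $Z$ is simply connected.
\end{Lemma}

\begin{proof}
Let $\pi:Z'\to Z$ be a connected \'etale cover of degree $d$, with Stein factorisation $Z'\to B\to\PP^1$.
The map $B\to\PP^1$ is separable.
Suppose that it has ramification index $e$ at $b\in B$,
and let $m'$ and $m$ be the multiplicities of the fibres at $b$ and at its image.
Since $\pi$ is \'etale, $em'=m$.
Thus $B\to\PP^1$ is tame with at most two branch points, and the indices at two different branch points are coprime.
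Such a cover is trivial.
So $Z'$ is an elliptic surface over $\PP^1$ with the same multiplicities as $Z$, and $\chi(\OO_{Z'})=d\chi$.
Comparing \eqref{eq:K} for $Z'$ with $K_{Z'}=\pi^*K_Z$ gives $d\chi=\chi$, so $d=1$.
\end{proof}

\section{Generic elliptic surfaces with given jacobian}
\label{s:gen}

In this section $J$ is supersingular.
We fix an algebraically closed subfield $k_0\subset k$ over which $J$ and its fibration are defined.
Then $H$ is defined over $k_0$ as well.

\subsection{Parameters}
\label{ss:par}

Let $\xi\in\WC(k)$ be such that $Z_\xi$ has multiple fibres exactly at $s_1,\hdots,s_r$,
of multiplicities $m_1,\hdots,m_r$ prime to $p$.
We allow $r=0$.
The $p$-primary part of $\xi$ has trivial local invariants.
By \eqref{eq:OS} and \eqref{eq:dim} we can therefore write
\begin{eqnarray}
\label{eq:xi}
\xi=\tau+\beta(u),
\end{eqnarray}
where $\tau$ has order $M$ prime to $p$ and $u\in H(k)$.

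The class $\tau$ is defined over the algebraic closure $k_1$ of $k_0(s_1,\hdots,s_r)$.
Indeed, let $V'\subset\PP^1$ be the complement of the $s_i$ and of the points under singular fibres of $J$.
By \eqref{eq:local}, any lift of $\tau$ to $H^1(k(s),E[M])$ is unramified on $V'$.
So it lies in $H^1(V'_k,J[M])=H^1(V'_{k_1},J[M])$.
The continuous parameters of $Z_\xi$ are thus $s_1,\hdots,s_r$ and $u$.

\begin{Definition}
\label{Def:gen}
The surface $Z_\xi$ is \emph{generic} if $k_0(s_1,\hdots,s_r,u)$ has transcendence degree $r+p_g$ over $k_0$.
\end{Definition}

If $k$ is uncountable, we can take $k_0$ countable.
Then the definition only excludes countably many proper closed subsets of $(\PP^1)^r\times H$,
and by \ref{ss:local} generic surfaces exist for any multiplicities prime to $p$.

\subsection{Example: Torsion sections}
\label{ss:tors}

Let $J$ be rational.
Let $G\subset\MW(J)$ be a non-trivial finite subgroup of order prime to $p$ which is cyclic or isomorphic to $(\Z/2\Z)^2$.
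Choose a Galois cover $B=\PP^1\to\PP^1$ with group $G$ whose branch points lie under smooth fibres.
On the base change $X=J\times_{\PP^1}B$,
let each element of $G$ act as the deck transformation composed with the corresponding translation.
This action is free, and $Z=X/G$ is an elliptic surface with jacobian $J$.
Its class is the image of the cover under $H^1(k(s),G)\to\WC(k)$,
so its local invariants are the local monodromies of $B\to\PP^1$.
The zero section of $X$ maps onto a rational multisection of $Z$.

We say that these surfaces $Z$ are of \emph{torsion type}.
They are never simply connected.
For $G=\Z/2\Z$ they are the Enriques surfaces of \cite[3.6]{HS}.
For all other $G$ they have Kodaira dimension one.

\subsection{The classification}

\begin{Theorem}
\label{Thm:main}
Let $J$ be a supersingular jacobian elliptic surface with a singular fibre and with ordinary generic fibre.
Let $Z$ be a generic elliptic surface with jacobian $J$ and with multiplicities prime to $p$.
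Then $Z$ has a rational multisection if and only if
\begin{enumerate}[(i)]
\item $Z$ is a rational, Enriques or K3 surface, or
\item $Z$ is of torsion type.
\end{enumerate}
In all other cases $Z$ contains only finitely many rational curves.
\end{Theorem}

\begin{Remark}
The generic fibre is ordinary whenever the $j$-invariant is not constant.
The assumption cannot be dropped.
If $E$ is supersingular, then multiplication by $N$ is purely inseparable.
Hence every twist of $p$-power order has a purely inseparable multisection, and this is a rational curve.
\end{Remark}

One implication of the theorem is immediate.
Rational surfaces are covered by rational curves, and torsion type was dealt with in \ref{ss:tors}.
On a K3 surface, in any characteristic, every ample divisor is linearly equivalent to a sum of rational curves
by the theorem of Bogomolov and Mumford (see \cite{LL}).
At least one of these curves is a multisection.
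Enriques surfaces occur in Theorem \ref{Thm:main} only for odd $p$, and then we apply the same argument to the K3 cover.

The converse occupies the next two sections.
The idea is to move the parameters of \ref{ss:par} to the boundary.
For $p_g=0$ we let the multiple fibres collide.
For $p_g>0$ we send $u$ to infinity in the unipotent group $U$.

\section{Reduction on small discs}
\label{s:disc}

\subsection{Set-up}
\label{ss:setup}

Let $\Omega$ be an algebraic closure of $k(t)$.
Fix an absolute value on $\Omega$ which is trivial on $k$ and satisfies $|t|>1$.
Its residue field is $k$.
Let $\KK$ be the completion of $\Omega(y)$ for the Gauss norm, and let $\RR\subset\KK$ be the valuation ring.
The residue field of $\RR$ is $k(y)$.

Choose a point $s_0\in\A^1(k)$ and a uniformiser $x$ of the completed local ring at $s_0$, which thus becomes $k[[x]]$.
For $\lambda\in\Omega$ with $0<|\lambda|<1$, the substitution
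\begin{eqnarray}
\label{eq:subst}
x=\lambda y
\end{eqnarray}
defines a local homomorphism $k[[x]]\to\RR$.
The residue of $(s-s_0)/\lambda$ is a non-zero multiple of $y$, so we obtain an embedding $\Omega(s)\hookrightarrow\KK$.
Its image is dense, since $x$ is a power series in $s-s_0$ with coefficients in $k$.
Geometrically, we are restricting to the disc of radius $|\lambda|$ around $s_0$.

\subsection{The obstruction}

Let $\EE$ be an elliptic curve over $k(s)$ with good reduction $E_0$ at $s_0$.
We use the same letter for its model over $k[[x]]$.
Let $G\subset\EE(k[[x]])$ be a finite subgroup which injects into $E_0(k)$.

\begin{Proposition}
\label{Prop:obs}
Let $\xi\in H^1(\Omega(s),\EE)$.
Assume that the restriction of $\xi$ to $\KK$ is induced by a $G$-torsor $\gamma$ over $\RR$.
Let $B$ be the smooth projective curve over $k$ given by a connected component of the reduction of $\gamma$ to $k(y)$.
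If $\xi$ splits over a finite extension $L/\Omega(s)$ of genus $g\leq 1$, then $B$ has genus at most $g$.
\end{Proposition}

\begin{proof}
Let $\tilde B\to\PP^1$ be the normalisation of the $y$-line in the reduction of $\gamma$.
It is a disjoint union of copies of $B$.
The group $G$ acts freely on $E_0\times\tilde B$, because it acts by translations on the first factor.
Hence
\[
E_0\times\tilde B\longrightarrow\Sigma=(E_0\times\tilde B)/G
\]
is a finite \'etale cover of a projective surface.

The quotient $(\EE_\RR\times_\RR\gamma)/G$ is proper over $\RR$.
Its generic fibre is the torsor $\xi_\KK$, and its special fibre is the generic fibre of $\Sigma\to\PP^1$.
Embed $L$ over $\Omega(s)$ into an algebraic closure of $\KK$.
Then $L$ is dense in the finite extension $L\KK$ of $\KK$, so both fields have the same residue field.
This is a finite extension $k(D)$ of $k(y)$, with $D$ a smooth projective curve.
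The genus of a function field over an algebraically closed valued field does not increase on passing to such a residue field
(the genus inequality, see \cite{GMP}).
Thus $D$ has genus at most $g$.

By the valuative criterion, an $L$-point of $\xi$ specialises to a $k(D)$-point of the special fibre.
This gives a morphism $D\to\Sigma$ which dominates the $y$-line.
Let $D'$ be a connected component of the pull-back of $E_0\times\tilde B$ to $D$.
Being \'etale over a curve of genus at most one, $D'$ has the same genus as $D$.
As $D'$ dominates $B$, the claim follows.
\end{proof}

\subsection{Colliding multiple fibres}
\label{ss:collide}

As a first application we prove Theorem \ref{Thm:main} for $p_g=0$.
Here the generic fibre need not be ordinary.

\begin{Proposition}
\label{Prop:collide}
Let $J$ be rational.
Let $Z=Z_\xi$ be generic of Kodaira dimension one, with multiplicities prime to $p$.
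If $Z$ has a rational multisection, then it is of torsion type.
\end{Proposition}

\begin{proof}
We have $r\geq 2$, and the multiplicities are not $(2,2)$.
Since $\Br(J)=0$, the class $\xi$ is determined by its local invariants.
Let $M$ be its order.
After fixing a primitive $M$-th root of unity,
\eqref{eq:local} identifies the local invariant at $s_i$ with a point $\tau_i\in J_{s_i}[M]$ of order $m_i$.

Let $V\subset\A^1_{k_0}$ be the locus of smooth fibres of $J$.
Let $T_i$ be the connected component of the finite \'etale $V$-scheme $J[M]$ that contains $\tau_i$.
Then $(\tau_1,\hdots,\tau_r)$ is a generic point of the irreducible variety $T_1\times\hdots\times T_r$ over $k_0$.
Any two generic points are conjugate over $k_0$.
Hence the surface defined by any other generic point has a rational multisection, too.
We now choose a convenient one.

Fix $s_0\in V(k_0)$ and arbitrary points $\bar\tau_i\in T_i(k_0)$ above $s_0$.
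Put $y_1=1$, and let $y_2,\hdots,y_r\in k$ be algebraically independent over $k_0$.
We use \ref{ss:setup} with $x=s-s_0$ and $\lambda=1/t$.
Over $k[[x]]$ the group scheme $J[M]$ is constant, with group $G=J_{s_0}[M]$.
Evaluating the section through $\bar\tau_i$ at $x=\lambda y_i$ gives a point $\tau_i'\in T_i(\Omega)$ above $s_0+\lambda y_i$.
The $r$ elements $s_0+\lambda y_i$ are algebraically independent over $k_0$,
so $(\tau_1',\hdots,\tau_r')$ is again a generic point.
Let $\xi'\in\WC(\Omega)$ be the class with these local invariants,
and lift it to $\gamma\in H^1(\Omega(s),E[M])$.

To compute $\gamma$ over $\KK$, choose a connected finite \'etale cover $C\to V$ which trivialises $J[M]$,
a point of $C$ above $s_0$, and an isomorphism $G\cong\mu_M^2$.
Over $\Omega(C)$, the class $\gamma$ is given by two non-zero functions $h_1,h_2$ modulo $M$-th powers.
We may take them regular on $C_\Omega$.
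Through \eqref{eq:subst} they become elements of the Tate algebra $\hat\Omega\langle y\rangle$,
where $\hat\Omega$ is the completion of $\Omega$.
By \eqref{eq:local}, their vanishing orders modulo $M$ at a point of the disc $|y|\leq 1$ form the local invariant of $\xi'$ there.
This invariant is $\bar\tau_i\in G$ at $y=y_i$, and zero elsewhere.
By Weierstrass preparation, each $h_l$ is a polynomial in $y$ times a unit.
Every unit of $\hat\Omega\langle y\rangle$ is an $M$-th power.
So up to $M$-th powers each $h_l$ is a product of powers of the $y-y_i$.

It follows that $\gamma$ extends over $\RR$.
Its reduction is the $G$-cover of $\PP^1$ with monodromy $\bar\tau_i$ at $y_i$ and $-\sum\bar\tau_i$ at $\infty$,
unramified elsewhere.
By Proposition \ref{Prop:obs}, the components of this cover are rational.
A non-trivial tame abelian cover $\PP^1\to\PP^1$ is either cyclic with two branch points,
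or it has group $(\Z/2\Z)^2$ and three branch points of order two.
If $\sum\bar\tau_i\neq 0$, then there are $r+1\geq 3$ branch points, which forces the excluded multiplicities $(2,2)$.
Therefore
\[
\bar\tau_1+\hdots+\bar\tau_r=0,
\]
and either $r=2$, or $r=3$ and all $m_i=2$.

This holds for every choice of the $\bar\tau_i$.
Hence each $T_i$ has only one point above $s_0$.
In other words, $T_i$ is a torsion section $P_i\in\MW(J)$, and $\sum P_i=0$.
The $P_i$ generate a cyclic group if $r=2$, and a group $(\Z/2\Z)^2$ if $r=3$.
The cover of $\PP^1$ with this group and with monodromy $P_i$ at $s_i$ is rational.
By \ref{ss:tors} it defines a surface of torsion type with the same local invariants as $Z$.
The two surfaces thus coincide.
\end{proof}

\section{Twists of $p$-power order}
\label{s:wild}

Throughout this section $E$ is ordinary.
Supersingularity of $J$ will enter only through the dimension of $U$.
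We first describe the twists $\beta(u)$ by Artin--Schreier--Witt equations.
These equations turn out to be linear in $u$, which allows us to compute their reductions on small discs.

\subsection{The \'etale part of a twist}
\label{ss:theta}

Let $V\subset\A^1$ be the open set over which the fibres of $J$ are smooth and ordinary, and let $f:J_V\to V$ be the fibration.
Let $\varphi:J_V\to\EE$ be the $n$-fold relative Frobenius isogeny, where $N=p^n$.
The subgroup $J_V[N]/\ker\varphi$ of $\EE$ is \'etale and cyclic of order $N$.
Choose a connected finite \'etale Galois cover $C\to V$ over which it becomes $\Z/N\Z$.
By Cartier duality we have an exact sequence
\begin{eqnarray}
\label{eq:conn-et}
0\to\mu_N\to J_C[N]\to\Z/N\Z\to 0.
\end{eqnarray}

The direct images of $\mu_N$ under $f$ in degrees one and two are $J_V[N]$ and $\Z/N\Z$.
The second one defines the fibre degree $H\to\Z/N\Z$, which vanishes on the connected group $U$.
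For perfect $T$, the Leray spectral sequence and \eqref{eq:conn-et} thus give homomorphisms
\begin{eqnarray}
\label{eq:theta}
\;\;\;\;\; U(T)\to H^1(V\times T,J_V[N])\to H^1(C\times T,J_C[N])\to H^1(C\times T,\Z/N\Z),
\end{eqnarray}
functorial in $T$.
We denote the composite by $\theta$.
For $u\in U(\Omega)$, the image of $u$ under the first map induces the class $\beta(u)\in\WC(\Omega)$.
This follows from the functoriality of the spectral sequence for $\mu_N\to\mathbb{G}_m$.
Consequently, over $\Omega(C)$ the class $\varphi_*\beta(u)$ is induced by $\theta(u)$ through $\Z/N\Z\subset\EE(C)$.

The next lemma is related to the results on purely inseparable multisections of K3 surfaces in \cite{BL} and \cite{Zou}.

\begin{Lemma}
\label{Lem:finite}
The kernel of $\theta$ on $U(k)$ is finite.
\end{Lemma}

\begin{proof}
We check the three maps in \eqref{eq:theta} for $T=\Spec k$.
The first one has finite kernel because $\beta$ does.
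The kernel of the second is the finite group $H^1(\Gal(C/V),J_C[N](C))$.
The kernel of the third is a quotient of $H^1(C,\mu_N)$.
This is an extension of $\Pic(C)[N]$ by $\OO(C)^*/\OO(C)^{*N}$, and both groups are finite.
\end{proof}

\subsection{Normal forms}
\label{ss:normal}

Let $A$ be the perfection of the ring $\OO(C)$.
We write $\Ga=W_1$ and $W_2$ for the perfect groups of Witt vectors of length one and two.
We denote by $\Fr$ the map which raises all coordinates to the $p$-th power, and we put $\wp=\Fr-1$.
Passing to the perfection does not change \'etale covers.
So for a perfect $k$-algebra $R$ and $a\leq n$, Artin--Schreier--Witt theory identifies the $p^a$-torsion of $H^1(C\times\Spec R,\Z/N\Z)$ with
\[
H^1(C\times\Spec R,\Z/p^a\Z)=W_a(A\otimes R)/\wp W_a(A\otimes R).
\]
The class of $h$ for $a=1$ corresponds to that of $(0,h)$ for $a=2$.
We write $\equiv$ for congruence modulo the image of $\wp$.
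The following is an explicit case of Serre's duality for unipotent groups \cite{Serre-pro}.

\begin{Lemma}
\label{Lem:normal}
\begin{enumerate}[(i)]
\item
For every homomorphism $\iota:\Ga\to U$ there is $c\in A$ such that $\theta(\iota(t))$ is the class of $tc$.
If $\iota$ has finite kernel, then $c\notin k$.
\item
For every homomorphism $\iota:W_2\to U$ with finite kernel there is $(c_0,c_1)\in W_2(A)$ with $c_0\notin k$
such that $\theta(\iota(t_0,t_1))$ is the class of
\[
(t_0,t_1)\cdot(c_0,c_1)=(t_0c_0,\;t_0^pc_1+t_1c_0^p).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
$(i)$
By functoriality it suffices to treat the universal point $t\in R=k[t^{1/p^\infty}]$.
Its image is killed by $p$ and vanishes at $t=0$.
Modulo $\wp$, every orbit of non-constant monomials under $\Fr$ contributes one copy of $A$.
Thus the class has a unique representative $\sum a_it^i$, where $i$ runs through positive integers prime to $p$.
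Additivity of $\theta\circ\iota$ means that
\[
\sum a_i\big((t+t')^i-t^i-t'^i\big)\equiv 0
\]
in two variables.
All monomials in this sum have total degree prime to $p$, so they lie in distinct orbits under $\Fr$.
For $i>1$ the coefficient of $t^{i-1}t'$ is $ia_i$, whence $a_i=0$.
We put $c=a_1$.
If $c\in k$, then $\theta\circ\iota$ vanishes on $\Ga(k)$.
By Lemma \ref{Lem:finite} this is impossible if $\iota$ has finite kernel.

$(ii)$
By $(i)$ there is $c_0\in A\setminus k$ such that $\theta(\iota(0,t_1))$ is the class of $(0,t_1c_0^p)$.
The map
\[
(t_0,t_1)\mapsto\theta(\iota(t_0,t_1))-(t_0,t_1)\cdot(c_0,0)
\]
is additive and functorial, and it depends only on $t_0$.
The computation in $(i)$ used nothing but additivity and functoriality.
So this map is given by $(0,t_0c)\equiv(0,t_0^pc^p)$ for some $c\in A$.
We put $c_1=c^p$.
\end{proof}

We shall expand these functions at a point $P\in C(k)$.
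Let $s_0\in V$ be the image of $P$.
The completed local rings at $P$ and $s_0$ agree; we write them as $k[[x]]$ and use the notation of \ref{ss:setup}.
Each element of $A$ becomes a power series in $x^{1/q}$ for some power $q$ of $p$.
A Witt vector with entries in the perfection of $\RR$ defines a torsor over $\RR$,
whose reduction is obtained by reducing the entries.

Any positive $j\in\Z[1/p]$ can be written as $j=ip^e$, with $e\in\Z$ and with an integer $i$ prime to $p$.
For $a\in k^*$, the class of $ay^j$ defines the curve
\begin{eqnarray}
\label{eq:AS}
v^p-v=a^{p^{-e}}y^i \;\;\;\text{ of genus }\;\;\tfrac12(p-1)(i-1).
\end{eqnarray}
This genus is positive unless $j\in p^{\Z}$.

\subsection{One parameter and a multiple fibre}

\begin{Proposition}
\label{Prop:one}
Let $\iota:\Ga\to U$ be a homomorphism with finite kernel.
Let $\xi_0\in\WC(k)$ have a local invariant of order $m\geq 2$, prime to $p$, at some point $s_0\in V$.
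Put
\[
\xi=\xi_0+\beta(\iota(t))\in\WC(\Omega),\;\;\;\;\Omega=\overline{k(t)}.
\]
Then $Z_\xi$ has no rational multisection.
If $(p-1)(m-1)\geq 4$, then it has no multisection of genus one either.
\end{Proposition}

\begin{proof}
Any field which splits $\xi$ also splits $\varphi_*\xi$, so we may argue with the latter class.
Choose $P\in C$ above $s_0$.
The function $c$ of Lemma \ref{Lem:normal} has an expansion
\[
c=c(P)+ax^j+\text{higher terms},\;\;\;\; a\neq 0,\; j=ip^e>0.
\]
The term $tc(P)$ lies in $\Omega=\wp\Omega$ and can be dropped.
Choose $\lambda$ with $t\lambda^j=1$.
After the substitution \eqref{eq:subst}, the element $t(c-c(P))$ is integral and reduces to $ay^j$.

The local invariant of $\varphi_*\xi_0$ at $s_0$ still has order $m$.
By \ref{ss:local}, it is induced by the Kummer class of $x$ through an embedding $\mu_m\hookrightarrow\EE(k[[x]])$.
Over $\KK$ this is the Kummer class of the unit $y$, since $\lambda$ is an $m$-th power.

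Thus Proposition \ref{Prop:obs} applies to $\varphi_*\xi$ with $G=\mu_m\times\Z/p\Z$.
By \eqref{eq:AS}, the curve $B$ is given by $y=w^m$ and
\[
v^p-v=a^{p^{-e}}w^{im}.
\]
Its genus is $\frac12(p-1)(im-1)\geq\frac12(p-1)(m-1)>0$. Both claims follow.
\end{proof}

\subsection{Two parameters}

If $U$ has dimension at least two, no multiple fibre is needed.
We use one parameter to cancel the terms of the other that would lead to a rational curve $B$.

\begin{Proposition}
\label{Prop:two}
Assume that $\dim U\geq 2$, and let $\xi_0\in\WC(k)$ be arbitrary.
Then there is a point $u'\in U(k[t^{1/p^\infty}])$, vanishing at $t=0$,
such that the surface over $\Omega=\overline{k(t)}$ with class $\xi_0+\beta(u')$ has no rational multisection.
\end{Proposition}

A connected commutative unipotent group is isogenous to a product of Witt groups \cite[Ch.~VII]{Serre}.
Hence there is a homomorphism $\iota$ with finite kernel from $\Ga^2$ or from $W_2$ to $U$.
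By Lemma \ref{Lem:normal}, the class $\theta(\iota(t_0,t_1))$ is given by
\[
t_0c_0+t_1c_1\;\;\;\text{ resp. }\;\;\;(t_0,t_1)\cdot(c_0,c_1),\;\;\;\; c_0\notin k.
\]
We start with some normalisations that apply to both cases.

Composing $\iota$ with $\Fr^e$, for $e\in\Z$, replaces $(c_0,c_1)$ by $\Fr^{-e}(c_0,c_1)$.
So we may assume that $c_0$ lies in $\OO(C)$ and is not a $p$-th power there.
Choose $P\in C(k)$ such that $dc_0$ does not vanish at $P$
and such that $\xi_0$ has trivial local invariant at the image $s_0$ of $P$.
Then $\xi_0$ is trivial over $\KK$ for every choice of $\lambda$.

Subtracting the constant vector $(c_0(P),c_1(P))$, in $\Ga^2$ resp.\ $W_2$,
does not change the class when $t_0,t_1$ lie in an algebraically closed field.
Thus we may assume that $c_0=x$ is a uniformiser at $P$ and that
\[
c_1=\sum_{j>0}a_jx^j\in k[[x^{1/q}]].
\]
By Proposition \ref{Prop:obs}, applied to $\varphi_*(\xi_0+\beta(u'))$,
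it remains to find $u'=\iota(t_0,t_1)$ and $\lambda$
such that $\theta(u')$ extends over $\RR$ with a curve $B$ of positive genus.

\subsubsection{Proof for $\Ga^2$}

\textbf{Claim:} there is an exponent $j\notin p^\Z$ with $a_j\neq 0$.

Assume the contrary.
After enlarging $q$, the function $c_1^q$ lies in $\OO(C)$ and is an additive power series in $x$.
Let $\Gamma\subset\A^2$ be the closure of the image of $(x,c_1^q):C\to\A^2$.
The graph of the power series is a formal subgroup.
It is Zariski dense in the irreducible curve $\Gamma$, and its square is dense in $\Gamma\times\Gamma$.
Hence $\Gamma+\Gamma\subset\Gamma$, so $\Gamma$ is a proper closed subgroup of $\A^2$.
As such it lies in the kernel of a non-zero additive polynomial.
This gives a non-trivial relation
\[
\sum_e\alpha_ex^{p^e}+\sum_e\alpha'_ec_1^{p^e}=0
\]
with finitely many coefficients in $k$.
For $b\in k$ put $t_0=\sum(b\alpha_e)^{p^{-e}}$ and $t_1=\sum(b\alpha_e')^{p^{-e}}$.
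Multiplying the relation by $b$ shows that $t_0x+t_1c_1\equiv 0$.
As $b$ varies, we obtain infinitely many points in the kernel of $\theta\circ\iota$.
This contradicts Lemma \ref{Lem:finite} and proves the claim.

Now let $j$ be the least exponent as in the claim. Define
\[
t_1=t,\;\;\;\; t_0=-\sum_{p^e<j}(a_{p^e}t)^{p^{-e}}.
\]
Here $e$ runs through $\Z$, and only finitely many terms are non-zero.
Since $a_{p^e}tx^{p^e}\equiv(a_{p^e}t)^{p^{-e}}x$, we find
\[
t_0x+t_1c_1\equiv t\,(a_jx^j+\text{higher terms}).
\]
Choose $\lambda$ with $t\lambda^j=1$.
Then the right-hand side is integral and reduces to $a_jy^j$.
By \eqref{eq:AS}, the curve $B$ has positive genus. \qed

\subsubsection{Proof for $W_2$}

If there is an exponent $j<p$ with $j\notin p^\Z$ and $a_j\neq 0$, let $j$ be the least one.
Otherwise put $j=p$. Define
\[
t_0=t,\;\;\;\; t_1=-\sum_{p^e<j}(a_{p^e}t^p)^{p^{1-e}}.
\]
Since $a_{p^e}t^px^{p^e}\equiv(a_{p^e}t^p)^{p^{1-e}}x^p$, we find
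\[
(t_0,t_1)\cdot(x,c_1)=(tx,0)+(0,\,t^pc_1+t_1x^p)\equiv\big(tx,\;t^p(a_jx^j+\text{higher terms})\big).
\]
Choose $\lambda$ with $t^p\lambda^j=1$.
Then $|t\lambda|\leq 1$, so this Witt vector is integral.

If $j<p$, then $|t\lambda|<1$, and the vector reduces to $(0,a_jy^j)$.
The curve $B$ has positive genus by \eqref{eq:AS}.
If $j=p$, then $t\lambda=1$, and the reduction is $(y,a_py^p)$.
Its first entry defines a connected cover, so $B\to\PP^1$ is Galois with group $\Z/p^2\Z$.
Since $\PGL_2(k)$ has no element of order $p^2$, the curve $B$ is not rational.
This completes the proof of Proposition \ref{Prop:two}. \qed

\subsection{Proof of Theorem \ref{Thm:main}}

Let $Z=Z_\xi$ be generic of Kodaira dimension one.
The case $p_g=0$ is Proposition \ref{Prop:collide}.
Otherwise we have either $p_g\geq 2$, or $p_g=1$ and $r\geq 1$.
We have to show that $Z$ has no rational multisection.

Recall from \eqref{eq:dim} that $\dim U=p_g$.
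If $p_g\geq 2$, we apply Proposition \ref{Prop:two} with $\xi_0=\xi$.
If $p_g=1$, we apply Proposition \ref{Prop:one} with $\xi_0=\xi$, with an isogeny $\iota:\Ga\to U$ and with $s_0=s_1$.
This is possible because $s_1$ is transcendental over $k_0$ and thus lies in $V$.
In both cases we obtain $u'\in U(k[t^{1/p^\infty}])$, vanishing at $t=0$, such that the class
\[
\xi'=\xi+\beta(u')=\tau+\beta(u+u')
\]
defines a surface without rational multisection.
Here we use the notation of \eqref{eq:xi}.

By \ref{ss:par}, the class $\tau$ is defined over $k_1$, and $u$ is a generic point over $k_1$ of a component of $H$.
The point $u+u'$ lies on the same component and specialises to $u$ at $t=0$.
Hence it is generic over $k_1$ as well.
So there is a $k_1$-isomorphism between the algebraic closures of $k_1(u)$ and $k_1(u+u')$ which takes $u$ to $u+u'$.
It takes $\xi$ to $\xi'$.
By \ref{ss:ell}, the surface $Z_\xi$ has no rational multisection either. \qed

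\section{Applications to unirationality}
\label{s:appl}

A surface with only finitely many rational curves is not uniruled, let alone unirational.
Since surfaces of torsion type are not simply connected, Theorem \ref{Thm:main} has the following consequence.

\begin{Corollary}
In the situation of Theorem \ref{Thm:main}, assume that $Z$ is simply connected of Kodaira dimension one.
Then $Z$ is supersingular, but not uniruled.
\end{Corollary}

By Lemma \ref{Lem:pi1}, this applies for instance to the generic Dolgachev surfaces with multiplicities prime to $p$,
where $J$ is rational and $m_1,m_2$ are coprime.
We conclude with two series of examples which need only one transcendental parameter.

\subsection{Homotopy K3 surfaces}

Kodaira's homotopy K3 surfaces \cite{Kodaira} include the complex elliptic surfaces over $\PP^1$ with $\chi=2$
and a single multiple fibre of odd multiplicity.
In the next theorem we allow even multiplicities as well.

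\begin{Theorem}
\label{Thm:hK3}
Assume that $k\neq\bar\F_p$, and let $m\geq 2$ be prime to $p$.
There is an elliptic surface $Z$ over $k$ with a single multiple fibre, of multiplicity $m$, such that
\begin{enumerate}[(i)]
\item $Z$ is simply connected with $h^1(\OO_Z)=0$, $p_g(Z)=1$ and $\rho(Z)=b_2(Z)=22$;
\item $Z$ contains only finitely many rational curves;
\item if $(p-1)(m-1)\geq 4$, then every curve of genus one on $Z$ lies in a fibre.
\end{enumerate}
\end{Theorem}

\begin{proof}
We first exhibit a supersingular jacobian K3 surface $J$ over $\bar\F_p$ with a multiplicative fibre.
Such a fibre ensures that the generic fibre is ordinary.

For $p=2$, take the Frobenius pull-back of a semi-stable rational elliptic surface, as in \ref{ss:unirat} below.
For odd $p$, take the Kummer surface of the square of a supersingular elliptic curve, which has $\rho=22$.
Its double Kummer pencil consists of smooth rational curves $A_i$, $B_j$ and $C_{ij}$ for $1\leq i,j\leq 4$,
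where $C_{ij}$ joins $A_i$ and $B_j$.
The eight curves with indices at most two form a divisor of type $I_8$.
This divisor is a fibre of an elliptic fibration, and $C_{13}$ is a section.

By \ref{ss:local} there is $\xi_0\in\WC(\bar\F_p)$ with a single non-zero local invariant,
of order $m$ and located at a point of $V$.
By \eqref{eq:dim} there is an isogeny $\iota:\Ga\to U$.
Choose $t\in k$ transcendental over $\F_p$, and let $Z$ be the surface with class $\xi_0+\beta(\iota(t))$.
Then $(ii)$ and $(iii)$ follow from Proposition \ref{Prop:one}.
By \eqref{eq:K} we have $K_Z=(m-1)F_1$, so $p_g(Z)=1$.
The rest of $(i)$ follows from \ref{ss:ell} and Lemma \ref{Lem:pi1}.
\end{proof}

\begin{Remark}
Let $\xi$ be the class of the above surface $Z$.
Multiplication by $m$ gives a separable rational map of degree $m^2$ from $Z$ to the supersingular K3 surface $Z_{m\xi}$.
On this K3 surface the obstruction disappears, as it must, because K3 surfaces do have rational multisections.
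Proposition \ref{Prop:obs} does not see whether these multisections move.
For this reason it gives no information on Artin's conjecture itself.
\end{Remark}

\subsection{Twists of unirational surfaces}
\label{ss:unirat}

Let $S$ be a semi-stable rational jacobian elliptic surface over $\bar\F_p$,
for instance the one defined by a general pencil of plane cubics.
For a power $q$ of $p$, let $J$ be the jacobian elliptic surface
whose generic fibre is the pull-back of the generic fibre of $S$ under the $q$-th power Frobenius.
Each fibre of type $I_a$ is replaced by one of type $I_{qa}$, so $\chi(\OO_J)=q$.
The relative Frobenius is a dominant rational map $S\dashrightarrow J$.
Hence $J$ is unirational and therefore supersingular.

\begin{Theorem}
\label{Thm:twist}
Assume that $k\neq\bar\F_p$ and $q\geq 3$.
There is a simply connected supersingular elliptic surface $Z$ over $k$ without multiple fibres
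which is isomorphic to the unirational surface $J_k$ \'etale locally over $\PP^1$,
but which contains only finitely many rational curves.
\end{Theorem}

\begin{proof}
The generic fibre of $J$ is ordinary, and $\dim U=q-1\geq 2$ by \eqref{eq:dim}.
Apply Proposition \ref{Prop:two} over $\bar\F_p$ with $\xi_0=0$, and embed $\Omega$ into $k$.
The resulting surface $Z$ has no rational multisection.
Its class lies in $\Br(J_k)$, so $Z$ has sections \'etale locally over $\PP^1$ and no multiple fibres.
It is supersingular by \ref{ss:ell} and simply connected by Lemma \ref{Lem:pi1}.
\end{proof}

\end{document}
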